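\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\stp}{\operatorname{stp}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\AGL}{\operatorname{AGL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}

\title[The Borovik--Cherlin conjecture]{Groups of finite Morley rank with a generically $(n+2)$-transitive action on a set of rank $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Borovik--Cherlin conjecture: a connected group of finite Morley rank acting faithfully, transitively and generically $(n+2)$-transitively on a set of rank $n$ is $\PGL_{n+1}(F)$ acting on $\PP^n(F)$. The Cherlin--Zilber conjecture is not assumed. We also show that the theorem of Berkman and Borovik on generically $n$-transitive actions on abelian groups of rank $n$ holds for actions on arbitrary groups.
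\end{abstract}

\maketitle

\section{Introduction}

We prove two theorems. The first was conjectured by Borovik and Cherlin \cite[Problem 9]{borche}; see also \cite[Problem 36, p.~536]{abc}.

\begin{theorem}\label{main}
Let $G$ be a connected group of finite Morley rank acting definably, faithfully, transitively and generically $(n+2)$-transitively on a set $X$ of Morley rank $n\geqslant1$. Then $(G,X)$ is definably equivalent to $(\PGL_{n+1}(F),\PP^n(F))$ for an algebraically closed field $F$ of rank $1$.
\end{theorem}

\begin{theorem}\label{groups}
Let $G$ be a group of finite Morley rank acting definably, faithfully and generically $m$-transitively by automorphisms on a group $V$ of Morley rank $n$, where $m\geqslant n\geqslant1$. Then $m=n$, and $(G,V)$ is equivalent to $(\GL_n(F),F^n)$ for an algebraically closed field $F$.
\end{theorem}

Berkman and Borovik proved Theorem~\ref{groups} for elementary abelian $p$-groups $V$ with $p$ odd in \cite{bb22}, building on the sharp case \cite{bbsharp}, as a step towards Theorem~\ref{main}. In \cite{bb24} they extended it to solvable $V$, and raised the question of non-solvable $V$.

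Theorem~\ref{main} was known for $n=1$ by a theorem of Hrushovski, and for $n=2$ by work of Alt\i nel and Wiscons \cite{aw18}, who treated general $n$ under additional hypotheses in \cite{aw19}. Using work of Popov \cite{popov}, Freitag and Moosa \cite{fm} proved it for actions definable in algebraically closed fields of characteristic $0$, and with Jimenez \cite{fjm} for differentially closed fields of characteristic $0$. Recently Karhum\"aki and Ramsey \cite{kr} proved it for algebraically closed fields of any characteristic, and showed that it follows from the Cherlin--Zilber conjecture.

Borovik and Cherlin \cite{borche} bounded the degree of generic transitivity by a function of the rank. Passing to $G^\circ$ and its generic orbit, we obtain the optimal function from Theorem~\ref{main}.

\begin{corollary}
If a group of finite Morley rank acts definably and generically $t$-transitively on a set of rank $n\geqslant1$, then $t\leqslant n+2$.
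\end{corollary}

The proof of Theorem~\ref{main} is an induction through fixed point sets of involutions. In algebraic geometry, if an irreducible subvariety contains $k$ points in general position, then $k$ generic points of that subvariety are also in general position. The usual proof needs a topology, which we do not have. Lemma~\ref{key} is a quantitative substitute, and it is just strong enough for the induction. It leads to a family of hyperplanes in $X$, from which we build projective coordinates.

The idea of exploiting a strictly decreasing sequence of ranks, used in Lemma~\ref{key}, comes from \cite{borche}. The use of permutations of a generic tuple, together with the Frattini argument, goes back to \cite{borche,aw18,bb22}. Terminology follows \cite{abc} and \cite{bn}; for canonical bases and Morley sequences see \cite{pillay}.

\section{Useful Facts}

Throughout, groups have finite Morley rank and actions are definable. An action on $X$ is \emph{generically $k$-transitive} if it has an orbit on $X^k$ whose complement has smaller rank than $X^k$. If $X$ has degree $1$, this means that some orbit has full rank. The property then passes to the connected component of the group, and to equivariant quotients of transitive actions. For a connected transitive group it also passes to transitive finite covers. We write $d(A)$ for the definable hull of $A$.

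\begin{fact}\label{known}
{\rm (a)} {\rm (Hrushovski, \cite[Theorem 11.98]{bn})} A connected group acting faithfully and transitively on a set of rank $1$ is abelian and regular, or is $\AGL_1(F)$ on $F$, or is $\PGL_2(F)$ on $\PP^1(F)$, where $F$ is algebraically closed of rank $1$.

{\rm (b)} Theorem~\ref{main} holds if $n=2$ {\rm \cite{aw18}}, and if $(G,X)$ is definable in a pure algebraically closed field {\rm \cite[Theorem 2.9(a)]{kr}}.

{\rm (c)} Theorem~\ref{groups} holds if $V$ is connected and solvable {\rm \cite[Theorem 1]{bb24}}. Under the hypotheses of Theorem~\ref{groups}, $V$ is always connected {\rm \cite[Fact 2.1]{bb22}}.
\end{fact}

A group is \emph{$2$-unipotent} if it is a definable connected nilpotent $2$-group of bounded exponent. A group with no non-trivial $2$-unipotent subgroup is called a \emph{$U_2^\perp$-group}.

\begin{fact}\label{sylow}
{\rm (a)} Sylow $2$-subgroups are conjugate and locally finite, and their connected components are central products of a $2$-unipotent group and a $2$-torus {\rm \cite[\S I.6]{abc}}. They map onto the Sylow $2$-subgroups of definable quotients {\rm \cite{pw}}. In a connected group they are trivial or infinite {\rm \cite{bbc}}.

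{\rm (b)} Two involutions are conjugate or commute with a common involution {\rm \cite[Proposition 10.2]{bn}}.

{\rm (c)} A $2$-unipotent group acts trivially on an abelian $U_2^\perp$-group {\rm \cite[Proposition I.8.5]{abc}}.

{\rm (d)} A finite $2$-group acting on a connected group without involutions has a connected centraliser {\rm \cite[\S I.10]{abc}}.
\end{fact}

By (a), definable sections of $U_2^\perp$-groups are $U_2^\perp$-groups. Moreover, \emph{a $U_2^\perp$-group has only finitely many conjugacy classes of involutions}. Indeed, if $s$ is an involution in a Sylow $2$-subgroup $S$, then $[S^\circ,s]$ has finite index in the subgroup of $S^\circ$ inverted by $s$.

\begin{fact}\label{tori}
Let $G$ be connected.

{\rm (a)} If $T\leqslant G$ is a decent torus, for example the definable hull of a $2$-torus, then $C_G(T)$ is connected and has finite index in $N_G(T)$ {\rm \cite{ab}}.

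{\rm (b)} If $G$ is a $U_2^\perp$-group and $z\in G$ is an involution, then $C_G(z)/C_G^\circ(z)$ has exponent at most $2$ {\rm \cite{deloro}}.

{\rm (c)} If $G$ is a $U_2^\perp$-group and $a\in G$ is generic, then $d(a)$ is $2$-divisible and contains a maximal $2$-torus of $G$ {\rm \cite[Theorem 1]{burche}}.
\end{fact}

\begin{fact}\label{algebraic}
{\rm (a)} A simple group with a non-trivial $2$-unipotent subgroup is algebraic over an algebraically closed field of characteristic $2$ {\rm \cite{abc}}.

{\rm (b)} A connected definable group of automorphisms of a simple algebraic group consists of inner automorphisms {\rm \cite[Theorem 8.4]{bn}}. An infinite field has no non-trivial definable group of automorphisms {\rm \cite[Lemma I.4.5]{abc}}.

{\rm (c)} If $F$ has positive characteristic, an infinite simple definable subgroup of $\GL_r(F)$ is definably isomorphic to an algebraic group over $F$ {\rm \cite[Th\'eor\`eme 1]{poizat}}.

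{\rm (d)} If an abstract homomorphism between simple algebraic groups over an algebraically closed field has Zariski dense image, then the two groups have the same dimension {\rm \cite[Th\'eor\`eme A]{bt}}.
\end{fact}

\begin{fact}\label{alt}
Let $m\geqslant5$ be odd, and let $W$ be a perfect central extension of $\Alt(m)$ with kernel of odd order. In every faithful irreducible complex representation of $W$, a non-zero vector is fixed by some subgroup having an orbit of length at least $m-1$ on $\{1,\dots,m\}$.
\end{fact}

\begin{proof}
By Schur's theorem, $W$ is $\Alt(m)$ or $3.\!\Alt(7)$. An $m$-cycle fixes a non-zero vector in every irreducible representation of $\Sym(m)$, except those labelled $(m-1,1)$ and $(2,1^{m-2})$ \cite{swanson}. In these two, $\Alt(m-1)$ does. Inducing to $\Sym(m)$ settles the first case.

For a faithful character of $3.\!\Alt(7)$, the degree and the value at an element of order $7$ are $(6,-1)$, $(15,1)$, $(21,0)$ or $(24,(-1\pm\sqrt{-7})/2)$ \cite{atlas}. So that element has a fixed vector unless the degree is $6$. In degree $6$ the values at elements of orders $2,3,5$ are $2,0,1$, so a subgroup $\Alt(5)$ transitive on six points has a fixed vector.
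\end{proof}

\begin{fact}[cf.\ \cite{borche}]\label{fix}
In a faithful transitive action of a connected group $G$, a non-trivial element does not fix a generic set of points.
\end{fact}

\begin{proof}
Choose a finite tuple $\bar b$ with trivial stabiliser. If $g$ fixes a generic set and $h\in G$ is generic over $g,\bar b$, then $g$ fixes $h\bar b$. So $g=1$.
\end{proof}

\section{Morley sequences in general position}

We work with imaginaries, in a saturated structure in which Morley rank is finite and additive, as it is in a group of finite Morley rank. Let $X$ be a $\emptyset$-definable set of rank $n$, and let $B=\acl(B)$ be a small set. Let $p$ be a type over $B$ on $X$, of rank $c<n$, whose realisations have rank $n$ over $\emptyset$. Let $e$ be the canonical base of $p$, let $y_1,y_2,\dots$ be a Morley sequence in $p$, and put
\[
a_i=\rk(y_i/y_1,\dots,y_{i-1}).
\]
The sequence $(y_i)$ is totally indiscernible over $B$, so $n=a_1\geqslant a_2\geqslant\cdots$. Since $e$ is definable over an initial segment, $a_i=c$ for large $i$, and additivity gives
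\begin{equation}\label{cb}
\rk(e/y_1,\dots,y_i)=\sum_{h>i}(a_h-c)\qquad(i\geqslant0).
\end{equation}
Let $j$ be the last index with $a_j=n$. Let $l>j$ be least with $a_l=a_{l+1}$, and put $\delta=n-a_l$, so that $1\leqslant\delta\leqslant n-c$.

\begin{lemma}\label{key}
{\rm (a)} There is a stationary type on $X$ of rank $n-\delta$ whose canonical base has rank at most $j\delta+\delta(\delta-1)/2$.

{\rm (b)} Suppose $p$ has realisations $x_1,\dots,x_k$ with $\rk(x_1,\dots,x_k)=kn$. If $j<k$, then $n-c\geqslant2(k-j)+2$.
\end{lemma}

\begin{proof}
(a) Let $f$ be the canonical base of $\stp(y_{l+1}/y_1,\dots,y_l)$. Since $a_l=a_{l+1}$, this type does not fork over any $l-1$ of the points $y_1,\dots,y_l$. So $f$ is algebraic over any $l-1$ of them. The $y_i$ are independent over $B$, so for each $i\leqslant l$ the point $y_i$ is independent from $f$ over $B,y_1,\dots,y_{i-1}$. Hence
\[
\rk(f/B)=\rk(f/B,y_1,\dots,y_l)=0,
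\]
that is, $f\in B$.

Now $y_{l+1}$ has rank $n-\delta$ over $f$, and is independent from $y_1,\dots,y_l$ over $f$. By indiscernibility over $B$, the points $y_1,\dots,y_{l+1}$ are independent over $f$, each of rank $n-\delta$. As $f\in\acl(y_1,\dots,y_l)$ and $a_j>a_{j+1}>\dots>a_l$, we get
\[
\rk f=\sum_{i\leqslant l}\bigl(a_i-(n-\delta)\bigr)\leqslant j\delta+\frac{\delta(\delta-1)}2 .
\]

(b) Since $\acl(f)\subseteq B$, every $x_i$ realises $\stp(y_1/f)$. Therefore
\[
\rk f\geqslant\rk(x_1,\dots,x_k)-\rk(x_1,\dots,x_k/f)\geqslant k\delta .
\]
If equality held, the $x_i$ would be independent over $f$. Then $(x_1,\dots,x_{j+1})$ and $(y_1,\dots,y_{j+1})$ would have the same type, contrary to the choice of $j$. So $k\delta<j\delta+\delta(\delta-1)/2$, which gives $\delta\geqslant2(k-j)+2$.
\end{proof}

\section{Preliminary Results}

\subsection{Covers of alternating groups}

\begin{lemma}\label{finite}
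Let $m\geqslant5$ be odd, and let $\pi:W\to\Alt(m)$ be an epimorphism of finite groups. Let $E$ be a non-zero $\QQ W$-module whose restriction to any subgroup has fewer than $m$ non-isomorphic irreducible constituents. Then one of the following holds.
\begin{itemize}
\item[(i)] Some subgroup $W_1$, such that $\pi(W_1)$ has an orbit of length at least $m-1$, fixes a non-zero vector of $E$.
\item[(ii)] There are subgroups $W_2<W_1\leqslant\ker\pi$ with $|W_1:W_2|=2$, both normalised by a subgroup which maps onto $\Alt(m)$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that no proper subgroup of $W$ maps onto $\Alt(m)$, and that $E$ is irreducible. Then $W$ is perfect, its proper subgroups have index at least $m$, and its proper normal subgroups lie in $W_0=\ker\pi$. Also $W_0$ lies in the Frattini subgroup, so it is nilpotent. If $W$ acts trivially on $E$, then (i) holds. Otherwise we factor out the kernel and assume that $E$ is faithful.

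An abelian normal subgroup has fewer than $m$ homogeneous components on $E$. They are permuted transitively by $W$, so there is only one. Hence the subgroup is cyclic, and it is central because $W$ is perfect. In particular, if $|W_0|$ is even, then $W_0$ contains a central involution of $W$ and (ii) holds. So assume that $|W_0|$ is odd.

Suppose that some $P=O_p(W_0)$ is non-abelian. Put $Z=Z(P)$, and let $A/Z$ be a minimal normal subgroup of $W/Z$ inside $P/Z$. Then $Z(A)=Z$, and commutation makes $A/Z$ an irreducible symplectic $\mathbb F_pW$-module, of dimension $2a$ say. The $p$th power map induces an equivariant homomorphism $A/Z\to Z/Z^p$, which must be trivial. So a maximal isotropic subspace lifts to an elementary abelian group of order $p^{a+1}$ containing $\Omega_1(Z)$.

A character of this group occurring in $E\otimes\mathbb C$ has $p^a$ conjugates under $A$. They have the same non-trivial restriction to $\Omega_1(Z)$, so no two are Galois conjugate. Thus $p^a<m$. Since $W$ acts non-trivially on $A/Z$, the group $\Alt(m)$ is a section of $\operatorname{Sp}_{2a}(p)$, and $m!/2<p^{a(2a+1)}$. For $m=5$ this says $60<27$. For $m\geqslant7$ we have $2a+1\leqslant(m-1)/2$, so it gives $m!/2<(m-1)^{(m-1)/2}$, contrary to $m!\geqslant m^{m/2}$.

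Therefore $W_0$ is abelian, hence central, and Fact~\ref{alt} gives (i).
\end{proof}

\subsection{Actions of $2$-unipotent groups}

The next lemma is a variant of Alt\i nel's lemma on degenerate groups \cite[\S I.10]{abc}.

\begin{lemma}\label{unip}
A $2$-unipotent group $U$ acts trivially on a connected $U_2^\perp$-group $A$.
\end{lemma}

\begin{proof}
Take a counterexample with $\rk A$ minimal. By Fact~\ref{sylow}(c), $A$ is not abelian. If $U$ centralised $A/Z(A)$, each map $u\mapsto[a,u]$ would be a homomorphism $U\to Z^\circ(A)$, hence trivial. So we may assume that $Z(A)=1$. We may also assume that $U$ is faithful and elementary abelian. Let $\Gamma=AU\leqslant\operatorname{Aut}(A)$. Then $A\cap U$ is finite, and $U$ is a maximal $2$-unipotent subgroup of $\Gamma$.

An involution $i\in\Gamma$ normalises some conjugate $U_i$ of $U$. It then centralises $U_i$, since $[U_i,i]$ is a connected subgroup of $A\cap U_i$. By minimality, $U_i$ centralises $C_A^\circ(i)$. So $U_i$ is central in $C_\Gamma^\circ(i)=C_A^\circ(i)U_i$, and it is the only conjugate of $U$ normalised by $i$. It follows that $U_i=U_{i'}$ whenever $i$ and $i'$ commute.

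Choose involutions $u,v\in U$ in different cosets of $A$. For $a\in A$, the involutions $u$ and $v^a$ are not conjugate, so $U=U^a$ by Fact~\ref{sylow}(b). Thus $[A,U]\leqslant(A\cap U)^\circ=1$, a contradiction.
\end{proof}

\subsection{Basis of induction}

We prove Theorem~\ref{main} by induction on $n$. By Fact~\ref{known} we may assume, until the end of Section~\ref{proof}, that $(G,X)$ satisfies its hypotheses, that $n\geqslant3$, and that the theorem holds in smaller ranks. In particular:
\begin{quote}
(I) If a connected group acts transitively and generically $i$-transitively on a set of rank $c$, where $1\leqslant c<n$, then $i\leqslant c+2$. If $i=c+2$, the group induces $\PGL_{c+1}(F)$ on $\PP^c(F)$, with $\rk F=1$.
\end{quote}

\begin{lemma}\label{cover}
Suppose that $\rho:G\to\PGL_{n+1}(F)$ is a definable epimorphism with finite kernel, that $\rk F=1$, and that $\rho(G_x)$ fixes a point of $\PP^n(F)$ for some $x\in X$. Then Theorem~\ref{main} holds for $(G,X)$.
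\end{lemma}

\begin{proof}
Let $P$ be the stabiliser of that point, and let $D\leqslant P$ be a maximal torus. Then $T=\rho^{-1}(D)^\circ$ is a decent torus. Its centraliser is connected and maps into $D$, so it equals $T$. Hence the central subgroup $\ker\rho$ lies in $T$, and $\rho^{-1}(P)$ is connected. Comparing ranks gives $G_x=\rho^{-1}(P)$, and $\ker\rho=1$ by faithfulness.
\end{proof}

The following reduction to the algebraic case is modelled on \cite{kr}.

\begin{proposition}\label{even}
Theorem~\ref{main} holds for $(G,X)$ if $G$ has a non-trivial $2$-unipotent subgroup.
\end{proposition}

\begin{proof}
By (I), $G_x^\circ$ is maximal among proper definable connected subgroups of $G$. So every non-trivial definable connected normal subgroup is transitive. Let $A$ be a minimal such subgroup inside the subgroup $G^*$ generated by all $2$-unipotent subgroups.

If $A$ is abelian, it is regular, and $G_x$ acts generically $(n+1)$-transitively on $A$, contrary to Fact~\ref{known}(c). So $Z(A)$ is finite and $\bar A=A/Z(A)$ is simple. As $G^*$ does not centralise $A$, Lemma~\ref{unip} and Fact~\ref{algebraic}(a) show that $\bar A$ is algebraic over a field $F$ of characteristic $2$. By Fact~\ref{algebraic}(b), $G=AC_G^\circ(A)$. If $C_G^\circ(A)\neq1$, both factors are transitive, hence regular, and $\rk G\leqslant2n$, which is absurd. So $G=A$.

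Let $P$ be the image of $G_x^\circ$ in $\bar A$. By maximality, $P$ is Zariski closed or dense. If it is dense, so are its non-trivial normal subgroups. Then $P$ has no non-trivial abelian normal subgroup, so it has a dense definable simple normal subgroup. By Fact~\ref{algebraic}(c,d), this subgroup has the same rank as $\bar A$, a contradiction.

Thus $P$ is closed, and $X/Z(G)$ is a homogeneous variety of dimension $n/\rk F$ on which $\bar A$ is generically $(n+2)$-transitive. By Fact~\ref{known}(b), this is the action of a projective linear group on projective space, and so $\rk F=1$. Now apply Lemma~\ref{cover}.
\end{proof}

From now on \emph{$G$ is a $U_2^\perp$-group}. So whenever $\AGL_1(F)$ or $\PGL_r(F)$, $r\geqslant2$, is a definable section of $G$, the characteristic of $F$ is not $2$.

\subsection{A bound for tori}

The following is close to the bound on tori in \cite{borche}.

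\begin{lemma}\label{bound}
Let $U\leqslant G$ be a $2$-torus.

{\rm (a)} If $A_0<\dots<A_r$ are definable subgroups of $d(U)$, and each $A_i/A_{i-1}$ contains a non-trivial $2$-torus, then $r\leqslant n$.

{\rm (b)} If a finite group $W$ acts on $U$ through $N_G(U)$, then a family of pairwise orthogonal idempotents of $\QQ W$ has at most $n$ members with non-zero image in $\operatorname{End}(U)\otimes\QQ$.
\end{lemma}

\begin{proof}
(a) The group $d(U)$ has finitely many involutions. By Fact~\ref{fix}, some point stabiliser $S$ in $d(U)$ contains none of them. Then each $A_iS/A_{i-1}S$ is infinite, while $\rk(d(U)/S)\leqslant n$.

(b) Integer multiples $\varepsilon_1,\dots,\varepsilon_r$ of such idempotents are definable endomorphisms of $d(U)$. Let $A_i$ be the product of the images of $\varepsilon_1,\dots,\varepsilon_i$, with $A_0=1$. Then $\varepsilon_i$ kills $A_{i-1}$, but not the $2$-torus $\varepsilon_i(U)\leqslant A_i$. So (a) applies.
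\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

We pass to a saturated model. It is convenient to let $G$ act by automorphisms of the ambient structure, as a binding group does. To arrange this, name parameters for the given group $G_0$ and a point stabiliser $P_0$, and add a sort $S$ on which $G_0$ acts regularly on the right. Let $G$ be the group of permutations of $S$ commuting with $G_0$, and let $X=S/P_0$.

After naming a point of $S$ we recover the original structure and the original action, so ranks are unchanged. Each $g\in G$, extended by the identity on the old sorts, is an automorphism. It acts on $G$ by conjugation, and $G$ acts definably on every imaginary sort. Writing $G_b$ for the stabiliser of a finite tuple $b$, we have the following consequences.
\begin{itemize}
\item $\rk(G_b^\circ\, a)\leqslant\rk(a/b)$, and if equality holds then the orbit $G_b^\circ\, a$ is definable over $\acl(b)$.
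\item $G_b^\circ$ fixes $\acl(b)$ pointwise.
\item For $k\leqslant n+2$, a tuple $\bar x\in X^k$ lies in the generic orbit if and only if $\rk\bar x=kn$.
\end{itemize}
We call such a tuple \emph{generic}. Every permutation of its entries is induced by an element of $G$, and $G_{\bar x}^\circ$ is generically $(n+2-k)$-transitive on $X$.

\subsection{Involutions binding generic tuples}

\begin{definition}
An involution $z$ \emph{binds} a tuple of points if it fixes them and they all lie in one orbit of $C_G^\circ(z)$.
\end{definition}

\begin{lemma}\label{coprime}
Let $\bar x$ be a generic $k$-tuple with $k$ odd. Let $A_2<A_1\leqslant G_{\bar x}$ be definable subgroups with $|A_1:A_2|=2$. If both are normalised by an element $g$ which induces a $k$-cycle on $\bar x$, then some involution binds $\bar x$.
\end{lemma}

\begin{proof}
By the Frattini argument we may assume that $g$ normalises a Sylow $2$-subgroup $S$ of $A_1$. Some power of $g$ centralises $S^\circ$ and $S/S^\circ$, and so acts on $S$ through a cocycle $S/S^\circ\to S^\circ$. Hence $g$ induces an automorphism of finite order on $S$. Replacing $g$ by a suitable $g^{2^r}$, we make this order odd.

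Choose a finite $g$-invariant subgroup $S_0\leqslant S$ not contained in $A_2$. As $g$ centralises $S_0/(S_0\cap A_2)$, coprime action shows that $g$ centralises an involution $z\in S_0$. By Fact~\ref{tori}(b), $g^2\in C_G^\circ(z)$, and $g^2$ still induces a $k$-cycle.
\end{proof}

\begin{proposition}\label{bind}
Some involution binds a generic $n$-tuple.
\end{proposition}

\begin{proof}
Fix a generic tuple $(x_1,\dots,x_{n+2})$. If $n$ is odd, apply Lemma~\ref{coprime} to $(x_1,\dots,x_n)$. Take for $A_1$ and $A_2$ the setwise and pointwise stabilisers of $\{x_{n+1},x_{n+2}\}$ in $G_{x_1,\dots,x_n}$.

Let $n$ be even, and put $H=G_{x_1,\dots,x_{n+1}}$ and $L=G^\circ_{x_1,\dots,x_n}$. Suppose first that $H^\circ$ has no involutions. The group $L$ is generically $2$-transitive on $L/H^\circ$. The pointwise stabiliser of a pair in the generic orbit has no involutions, and has index $2$ in the setwise stabiliser. So the involutions of $L$ which swap such a pair form one non-empty $L$-class.

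The elements of $G$ which permute $x_1,\dots,x_n$ and fix $x_{n+1}$ normalise $L$ and $H^\circ$, so they preserve this class. Hence, for $z$ in the class, $C_G(z)$ induces $\Sym(n)$ on $x_1,\dots,x_n$. By Fact~\ref{tori}(b), $C_G^\circ(z)$ induces at least $\Alt(n)$, as required.

Now suppose that $H^\circ$ has an involution, so that a maximal $2$-torus $U$ of $H$ is non-trivial. Put $m=n+1$. Let $N$ be the normaliser of $U$ in the group of elements inducing even permutations on $x_1,\dots,x_m$. By the Frattini argument, the finite group $W=N/C_H(U)$ maps onto $\Alt(m)$.

Let $E$ be a simple module for the image of $\QQ W$ in $\operatorname{End}(U)\otimes\QQ$. Lemma~\ref{bound}(b), applied to the central idempotents of subgroups of $W$, shows that $E$ satisfies the hypothesis of Lemma~\ref{finite}.

In case (i) of that lemma, $\sum_{w\in W_1}w$ maps $U$ onto a non-trivial $2$-torus $U_1$ centralised by $W_1$. Let $z\in U_1$ be an involution. By Fact~\ref{tori}(a), the preimage of $W_1$ lies in $C_G(U_1)\leqslant C_G^\circ(z)$, so $z$ binds $n$ of the points $x_1,\dots,x_m$. In case (ii), Lemma~\ref{coprime} applies to the preimages of $W_2$ and $W_1$, with $k=m$.
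\end{proof}

\subsection{The core configuration}

Let $z$ be any involution binding a generic $k$-tuple, where $k\geqslant n$. Let $Y$ be the $C_G^\circ(z)$-orbit containing its entries, and put $c=\rk Y$. Then $1\leqslant c<n$ by Fact~\ref{fix}.

For $i\leqslant n+2$, the stabiliser of a generic $i$-tuple has finitely many classes of involutions. Equivalently for our purposes:
\begin{equation}\label{orbits}
\text{$C_G^\circ(z)$ has finitely many orbits on the generic $i$-tuples fixed by $z$.}
\end{equation}
Each of these orbits is therefore definable over $B=\acl(z)$. As $C_G^\circ(z)$ fixes $B$ pointwise, $Y$ is the set of realisations of a single type $p$ over $B$. We take $e$, $y_i$, $a_i$ and $j$ as in Section 3, and put
\[
M=G_e^\circ,\qquad \Pi=My_1 .
\]
Then $C_G^\circ(z)\leqslant M$ and $Y\subseteq\Pi$. Also $\Pi$ has rank $c$ and is definable over $\acl(e)$.

\begin{lemma}\label{cases}
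We have $j\geqslant k$, and $(c,j)$ is one of
\[
(n-1,n),\qquad(n-1,n+1),\qquad(n-2,n).
\]
In the last two cases $M$ acts on $\Pi$ as $\PGL_{c+1}(F)$ on $\PP^c(F)$, with $\rk F=1$, and $y_1,\dots,y_j$ is a projective frame.
\end{lemma}

\begin{proof}
For $i\leqslant\min(j,n+2)$, the tuple $(y_1,\dots,y_i)$ is generic and has rank $ic$ over $B$. By \eqref{orbits}, its orbit under $C_G^\circ(z)$ has rank $ic$. So $C_G^\circ(z)$ is generically $i$-transitive on $Y$, and $M$ is generically $i$-transitive on $\Pi$. By (I), $j\leqslant c+2$.

If $j<k$, then Lemma~\ref{key}(b) gives
\[
n-c\geqslant2(k-j)+2>n-j+2,
\]
that is, $j>c+2$, a contradiction. So $n\leqslant k\leqslant j\leqslant c+2\leqslant n+1$. The last assertion follows from (I).
\end{proof}

\begin{lemma}\label{section}
Suppose that $j=c+2$ and that $G^\circ_{y_1,\dots,y_j}$ fixes $e$. Then the stabiliser of a generic $(n+1)$-tuple contains a $2$-torus whose definable hull maps onto $(F^*)^c$.
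\end{lemma}

\begin{proof}
The group $G^\circ_{y_1,\dots,y_j}$ lies in $M$ and fixes a frame, so it lies in the kernel $R$ of the action of $M$ on $\Pi$. Extend $(y_1,\dots,y_j)$ by a tuple $\bar w$ to a generic $(n+2)$-tuple. The orbit $R\bar w$ has full rank and $R$ is normal in $M$, so $M=RM_{\bar w}$.

Hence the stabiliser in $M$ of the $n+1$ points $y_1,\dots,y_{j-1},\bar w$ induces the full diagonal group $(F^*)^c$ on $\Pi$. A maximal $2$-torus of this stabiliser maps onto the $2$-torsion of $(F^*)^c$. The definable hull of that torsion is $(F^*)^c$, because $\rk F=1$.
\end{proof}

\begin{lemma}\label{nobind}
The case $(c,j)=(n-1,n+1)$ does not occur. In particular, no involution binds a generic $(n+1)$-tuple.
\end{lemma}

\begin{proof}
In this case $e\in\acl(y_1,\dots,y_{n+1})$ by \eqref{cb}. By Lemma~\ref{section}, $G^\circ_{y_1,\dots,y_{n+1}}$ contains a $2$-torus $U_0$ such that $d(U_0)$ maps onto $(F^*)^{n-1}$. Extend $U_0$ to a maximal $2$-torus $U$ of $M_{y_1,\dots,y_n}$. Then $d(U)$ induces $(F^*)^{n-1}$ on $\Pi$, while $d(U_0)$ acts trivially there. Lemma~\ref{bound}(a) gives $2(n-1)\leqslant n$, contrary to $n\geqslant3$.
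\end{proof}

\begin{proposition}\label{hyper}
There is a stationary type on $X$ of rank $n-1$ whose canonical base has rank at most $n$.
\end{proposition}

\begin{proof}
Take $z$ as in Proposition~\ref{bind}. If $(c,j)=(n-1,n)$, then $p$ is such a type, by \eqref{cb}. So let $(c,j)=(n-2,n)$. If $a_{n+1}=a_{n+2}=n-1$, we apply Lemma~\ref{key}(a) with $\delta=1$.

Otherwise put $\bar y=(y_1,\dots,y_n)$. Then $\rk(e/\bar y)\leqslant1$ by \eqref{cb}. Let $L=G_{\bar y}^\circ$, $\mathcal E=Le$ and $R=L_e^\circ$. As $\bar y$ is a frame, $R$ fixes $\Pi$ pointwise. Conversely, $e$ is definable over finitely many points of $\Pi$. So $R$ is the connected component of the pointwise stabiliser of $\Pi$, and it is definable over $B$. We apply Fact~\ref{known}(a) to $\mathcal E$.

\smallskip
\emph{Case 1: $\rk\mathcal E=1$, and $L$ acts on $\mathcal E$ through an abelian group.}
Then $a_{n+1}=n-1$, and $\mathcal E$ is definable over $\acl(\bar y)$. The group $R$ is the connected kernel of the action on $\mathcal E$, so its code $r$ lies in $B\cap\acl(\bar y)$. Also $R\neq1$, as $\rk L\geqslant2n$. Since $R$ fixes $y_{n+1}$, Fact~\ref{fix} gives
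\[
n-1\geqslant\rk(y_{n+1}/r)\geqslant\rk(y_{n+1}/\bar y)=n-1 .
\]
By indiscernibility over $B$, the points $y_1,\dots,y_n$ are independent over $r$, each of rank $n-1$. So $\rk r=n^2-n(n-1)=n$, and $\stp(y_{n+1}/r)$ is the required type.

\smallskip
\emph{Case 2: $\mathcal E$ is a point, or $L$ acts on $\mathcal E$ as $\AGL_1(F')$ or $\PGL_2(F')$.}
We derive a contradiction.

First, \emph{every involution $u$ in a $2$-torus $U\leqslant L$ binds $\bar y$}. Indeed, $U$ fixes a point of $\mathcal E$, so after conjugating in $L$ we may assume that $U\leqslant R$. Extend $U$ to a maximal $2$-torus $U'$ of $R$. Since $R\trianglelefteq M$, the Frattini argument and Fact~\ref{tori}(a) give $M=RC_M(U')$, with $C_M(U')$ connected. So $C_G^\circ(u)$ contains a subgroup which is transitive on $\Pi$.

Second, \emph{the connected stabiliser $H^\circ\leqslant L$ of a generic $(n+1)$-tuple extending $\bar y$ contains a non-trivial $2$-torus}. If $\mathcal E$ is a point, this is Lemma~\ref{section}. Otherwise, since $L$ is generically $2$-transitive on $X$, a product of two conjugates of $H^\circ$ is generic in $L$. In the affine case, the image of $H^\circ$ therefore maps onto $F'^*$. In the projective case it has rank at least $2$, so it contains a Borel subgroup. The claim follows from Fact~\ref{sylow}(a).

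Now let $(x_1,\dots,x_{n+1})$ be generic, and let $u$ be an involution in a $2$-torus of its stabiliser. All generic $n$-tuples are conjugate to $\bar y$, so $u$ binds both $(x_1,\dots,x_n)$ and $(x_2,\dots,x_{n+1})$. This contradicts Lemma~\ref{nobind}.
\end{proof}

\subsection{Hyperplanes and pencils}

Let $q$ be a type given by Proposition~\ref{hyper}, and let $s\leqslant n$ be the rank of its canonical base. We call the $G$-conjugates $h$ of this canonical base \emph{hyperplanes}, and write $q_h$ for the corresponding type over $h$. A hyperplane $h$ \emph{passes through} a tuple if the entries are independent realisations of $q_h$.

By \eqref{cb}, if $h$ passes through an $s$-tuple $\bar y$, then $\bar y$ is generic and $h\in\acl(\bar y)$; also $s\geqslant1$. The orbit of $(h,\bar y)$ has rank at least $sn$, and the orbit of $h$ has rank at most $s$. Hence the latter has rank exactly $s$, and $G_h^\circ\,\bar y$ has rank $s(n-1)$. By stationarity, $G_h^\circ$ is transitive on the $s$-tuples through which $h$ passes.

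Thus, for $i\leqslant s$, the hyperplanes through a generic $i$-tuple form one orbit of its stabiliser, of rank $s-i$. Also $q_h$ cannot be realised by all entries of a generic $(s+1)$-tuple, since that would force $\rk h\geqslant s+1$.

Let $\bar x$ be a generic $(s-1)$-tuple. A \emph{pencil} at $\bar x$ is an orbit of $G_{\bar x}^\circ$ on the hyperplanes through $\bar x$. Pencils have rank $1$, and there are finitely many at $\bar x$, say $\nu$.

\begin{lemma}\label{pencil}
We have $s=n$, and $G_{\bar x}^\circ$ acts on each pencil $\alpha$ at $\bar x$ as $\PGL_2(F_\alpha)$ on $\PP^1(F_\alpha)$, with $\rk F_\alpha=1$. If $(\bar x,x)$ is generic, exactly one hyperplane $\pi_\alpha(x)\in\alpha$ passes through it.
\end{lemma}

\begin{proof}
The pairs $(h,x)$ such that $h\in\alpha$ passes through $(\bar x,x)$ form a single $G_{\bar x}^\circ$-orbit. It is a finite cover of the generic orbit on $X$, and it maps onto $\alpha$. So $G_{\bar x}^\circ$ is generically $(n+3-s)$-transitive on $\alpha$, and Fact~\ref{known}(a) gives the first statement. Similarly, $G^\circ_{\bar x,x}$ is generically $2$-transitive on $\alpha$, so it fixes at most one member of $\alpha$. But it fixes every hyperplane through $(\bar x,x)$.
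\end{proof}

\begin{lemma}\label{affine}
We have $\nu=1$. Let $(x_1,\dots,x_n)$ be generic, and let $L$ be its connected stabiliser. Then the action of $L$ on the pencils at the $n$ subtuples of length $n-1$ defines an epimorphism $L\to\prod_\alpha\AGL_1(F_\alpha)$ with finite kernel.
\end{lemma}

\begin{proof}
There are $n\nu$ pencils $\alpha$ at these subtuples. If $\alpha$ is a pencil at the subtuple omitting $x_i$, then $L$ fixes $\pi_\alpha(x_i)$, and acts on the rest of $\alpha$ as $\AGL_1(F_\alpha)$. Let $\bar L$ be the image of $L$ in $\prod_\alpha\AGL_1(F_\alpha)$. Choose $x$ so that $(x_1,\dots,x_n,x)$ is generic, and take $h_\alpha=\pi_\alpha(x)$ as the origin of $F_\alpha$. Then the image $\bar H$ of $L_x^\circ$ lies in $\prod_\alpha F_\alpha^*$.

The type of $x$ over $x_1,\dots,x_n,h_\alpha$ has rank $n-1$, so it is a non-forking extension of $q_{h_\alpha}$. If $h_\alpha$ and $h_\beta$ are interalgebraic over $x_1,\dots,x_n$, then $q_{h_\alpha}$ and $q_{h_\beta}$ are therefore parallel, and $h_\alpha=h_\beta$. For $\alpha\neq\beta$ this is impossible. Distinct pencils at one subtuple are disjoint, and for different subtuples all of $x_1,\dots,x_n,x$ would realise $q_{h_\alpha}$.

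So, for $\alpha\neq\beta$, the map $(\pi_\alpha,\pi_\beta)$ has an image of rank $2$ on the generic orbit of $L$. As $L_x^\circ$ is generically transitive on $X$, the group $\bar H$ projects onto $F_\alpha^*\times F_\beta^*$. By the Chinese Remainder Theorem, $\bar H$ generates the ring $\prod_\alpha F_\alpha$.

The group of translations $[\bar L,\bar L]$ is normalised by $\bar H$, so it is an ideal of this ring. It projects onto each factor, so it is the whole ring. Hence $\prod_\alpha F_\alpha$ is an equivariant image of the generic orbit of $L$, which has rank $n$. It follows that $\nu=1$ and that the fibres are finite. Now $\bar H$ is generically transitive on $\prod_\alpha F_\alpha$, so $\bar H=\prod_\alpha F_\alpha^*$. Finally, the connected kernel of $L\to\bar L$ preserves the finite fibres, so it is trivial by Fact~\ref{fix}.
\end{proof}

\subsection{The final identification}

The setwise stabiliser of a generic $(n-1)$-tuple acts on its unique pencil, normalising $\PGL_2$. By Fact~\ref{algebraic}(b) it induces no field automorphisms, so it preserves cross-ratios. Transporting by $G$, we obtain a $G$-invariant cross-ratio on all pencils, with values in a single field $F$ of rank $1$.

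Fix a generic tuple $(x_0,\dots,x_n,x_*)$. For distinct $a,b\in\{0,\dots,n\}$, let $\pi$ be the projection to the pencil at $(x_i)_{i\neq a,b}$. The hyperplanes $\pi(x_a)$, $\pi(x_b)$, $\pi(x_*)$ are distinct. Let $f_{ab}(x)$ be the coordinate of $\pi(x)$ when they are given the coordinates $\infty,0,1$, respectively.

Let $T$ be the connected stabiliser of $x_0,\dots,x_n$, and let $L_b$ be the connected stabiliser of the points $x_i$ with $i\neq b$. The maps $\chi_{ab}(t)=f_{ab}(tx_*)$ are homomorphisms $T\to F^*$. By Lemma~\ref{affine}, $L_b$ acts on the coordinates $(f_{ab})_{a\neq b}$ as $\AGL_1(F)^n$ with finite kernel, and $(\chi_{ab})_{a\neq b}$ maps $T$ onto $(F^*)^n$ with finite kernel. In particular, $\rk G=n^2+\rk L_b=n(n+2)$.

\begin{lemma}\label{cocycle}
For distinct $a,b,c$ we have $f_{ab}f_{bc}=f_{ac}$ on the generic set $Tx_*$.
\end{lemma}

\begin{proof}
Write characters additively, so that $\chi_{ba}=-\chi_{ab}$. Let $\bar T$ be the image of $T$ under all the $\chi_{ab}$, a connected abelian group of rank $n$. Let $\Lambda$ be the torsion-free group generated by the $\chi_{ab}$. By invariance of the cross-ratio, $\Sym(n+1)$ acts on $\bar T$ and on $\Lambda$ by permuting the indices.

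The characters $\sigma_b=\sum_{a\neq b}\chi_{ab}$ are non-zero, are permuted naturally, and have sum $0$. So they span a copy of the standard $n$-dimensional module in $\Lambda\otimes\QQ$. The central idempotent $\varepsilon$ of that module is a sum of $n$ orthogonal idempotents of $\QQ\Sym(n+1)$, each acting non-trivially on it. If $1-\varepsilon$ also acted non-trivially on $\Lambda\otimes\QQ$, then $\bar T$ would contain an almost direct product of $n+1$ infinite definable subgroups, which is impossible.

So $\Lambda\otimes\QQ$ is a sum of standard modules, and its restriction to $\Sym(\{a,b,c\})$ does not contain the sign representation. But $\chi_{ab}+\chi_{bc}+\chi_{ca}$ transforms by the sign, so it is $0$.
\end{proof}

Thus there is a definable map $\varphi=(X_0:\dots:X_n)$ from $Tx_*$ to $\PP^n(F)$ with $X_a/X_b=f_{ab}$. It has finite fibres and generic image. Consider the elements $g\in G$ for which there is $\rho(g)\in\PGL_{n+1}(F)$ such that
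\[
\varphi(gx)=\rho(g)\varphi(x)\qquad\text{for generic }x .
\]
They form a definable subgroup, on which $\rho$ is a definable homomorphism. This subgroup contains every $L_b$, and $\rho(L_b)$ contains the transvections $X_a\mapsto X_a+\lambda X_b$. So $\rho$ is onto. Since $G$ is connected of rank $n(n+2)$, the map $\rho$ is defined on all of $G$ and has finite kernel.

Fix $x\in X$. If $g,g'\in G$ are independent generics over $x$ and our parameters, then $g'g^{-1}$ and $gx$ are independent generics. Hence
\[
\rho(g)^{-1}\varphi(gx)=\rho(g')^{-1}\varphi(g'x).
\]
So this point of $\PP^n(F)$ does not depend on the generic element $g$, and it is therefore fixed by $\rho(G_x)$. Lemma~\ref{cover} now finishes the proof of Theorem~\ref{main}.\qed

\section{Proof of Theorem \ref{groups}}

We use induction on $n$. By Fact~\ref{known}(c), $V$ is connected, and it is enough to show that $V$ is solvable. Suppose that it is not. We may assume that $G$ is connected.

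By induction, $V$ has no proper infinite definable connected $G$-invariant normal subgroup, since $G$ would be generically $m$-transitive on a quotient of smaller positive rank. So $Z(V)$ is finite and $V/Z(V)$ is simple. We may assume that $V$ itself is simple. Then $m\geqslant n\geqslant3$.

If $V$ has a non-trivial $2$-unipotent subgroup, then it is algebraic and $G$ acts by inner automorphisms, by Fact~\ref{algebraic}. This gives $mn\leqslant n$, which is false. So $V$ is a $U_2^\perp$-group.

Suppose that $V$ has an involution. By Facts~\ref{sylow}(a) and \ref{tori}(c), for every $a$ in the generic orbit of $G$ on $V$, the group $d(a)$ is $2$-divisible and contains an involution. In particular $d(a)=d(a^2)$. So squaring is finite-to-one on this orbit, and $a^2$ is generic when $a$ is. Some $g\in G$ then sends $a$ to $a^2$, and so induces the squaring map on $d(a)$. That map is not injective, a contradiction.

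Hence $V$ has no involutions. As in \cite{bbsharp,bb22}, we use sign changes. Let $(v_1,\dots,v_m)$ be generic, and let $S$ be a Sylow $2$-subgroup of the group stabilising each set $\{v_i,v_i^{-1}\}$. Then $S$ induces all $2^m$ sign changes. Let $S_i$ be the subgroup of $S$ fixing $v_{i+1},\dots,v_m$. By local finiteness, the descending chain condition and Fact~\ref{sylow}(d), each $C_V(S_i)$ is connected. The elements $v_1,\dots,v_m$ show that
\[
V\geqslant C_V(S_0)>C_V(S_1)>\dots>C_V(S_m).
\]
Since $m\geqslant n$, the subgroup $C_V(S_1)$ has corank $1$ in $V$. By Fact~\ref{known}(a), the simple group $V$ is $\PGL_2(F)$, which has involutions. This contradiction proves Theorem~\ref{groups}.\qed

\begin{thebibliography}{99}

\bibitem{abc} T.~Alt\i nel, A.~Borovik and G.~Cherlin, \emph{Simple Groups of Finite Morley Rank}, Math. Surveys Monogr. 145, Amer. Math. Soc., 2008.

\bibitem{ab} T.~Alt\i nel and J.~Burdges, On analogies between algebraic groups and groups of finite Morley rank, J. London Math. Soc. 78 (2008), 213--232.

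\bibitem{aw18} T.~Alt\i nel and J.~Wiscons, Recognizing $\PGL_3$ via generic $4$-transitivity, J. Eur. Math. Soc. 20 (2018), 1525--1559.

\bibitem{aw19} T.~Alt\i nel and J.~Wiscons, Towards the recognition of $\PGL_n$ via a high degree of generic transitivity, Comm. Algebra 47 (2019), 206--215.

\bibitem{bbsharp} A.~Berkman and A.~Borovik, Groups of finite Morley rank with a generically sharply multiply transitive action, J. Algebra 513 (2018), 113--132.

\bibitem{bb22} A.~Berkman and A.~Borovik, Groups of finite Morley rank with a generically multiply transitive action on an abelian group, Model Theory 1 (2022), 1--14; arXiv:2107.09997.

\bibitem{bb24} A.~Berkman and A.~Borovik, Groups acting generically multiply transitively on solvable groups, arXiv:2402.06987.

\bibitem{bt} A.~Borel and J.~Tits, Homomorphismes ``abstraits'' de groupes alg\'ebriques simples, Ann. of Math. 97 (1973), 499--571.

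\bibitem{bbc} A.~Borovik, J.~Burdges and G.~Cherlin, Involutions in groups of finite Morley rank of degenerate type, Selecta Math. 13 (2007), 1--22.

\bibitem{borche} A.~Borovik and G.~Cherlin, Permutation groups of finite Morley rank, in \emph{Model Theory with Applications to Algebra and Analysis, Vol.~2}, London Math. Soc. Lecture Note Ser. 350, Cambridge Univ. Press, 2008, 59--124.

\bibitem{bn} A.~Borovik and A.~Nesin, \emph{Groups of Finite Morley Rank}, Oxford Univ. Press, 1994.

\bibitem{burche} J.~Burdges and G.~Cherlin, Semisimple torsion in groups of finite Morley rank, J. Math. Log. 9 (2009), 183--200.

\bibitem{atlas} J.~Conway, R.~Curtis, S.~Norton, R.~Parker and R.~Wilson, \emph{Atlas of Finite Groups}, Oxford Univ. Press, 1985.

\bibitem{deloro} A.~Deloro, Steinberg's torsion theorem in the context of groups of finite Morley rank, J. Group Theory 12 (2009), 709--710.

\bibitem{fjm} J.~Freitag, L.~Jimenez and R.~Moosa, Finite-dimensional differential-algebraic permutation groups, J. Inst. Math. Jussieu 24 (2025), 603--626.

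\bibitem{fm} J.~Freitag and R.~Moosa, Bounding nonminimality and a conjecture of Borovik--Cherlin, J. Eur. Math. Soc. 27 (2025), 589--613.

\bibitem{kr} U.~Karhum\"aki and N.~Ramsey, The Borovik--Cherlin conjecture holds in ACF, arXiv:2609.02198.

\bibitem{pillay} A.~Pillay, \emph{Geometric Stability Theory}, Oxford Univ. Press, 1996.

\bibitem{poizat} B.~Poizat, Quelques modestes remarques \`a propos d'une cons\'equence inattendue d'un r\'esultat surprenant de Monsieur Frank Olaf Wagner, J. Symbolic Logic 66 (2001), 1637--1646.

\bibitem{pw} B.~Poizat and F.~Wagner, Liftez les Sylows! Une suite \`a ``Sous-groupes p\'eriodiques d'un groupe stable'', J. Symbolic Logic 65 (2000), 703--704.

\bibitem{popov} V.~Popov, Generically multiple transitive algebraic group actions, in \emph{Algebraic Groups and Homogeneous Spaces}, Tata Inst. Fund. Res., 2007, 481--523.

\bibitem{swanson} J.~Swanson, On the existence of tableaux with given modular major index, Algebr. Comb. 1 (2018), 3--21.

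\end{thebibliography}

\end{document}
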